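\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\mathrm{id}}

\title{Free groups and shapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Voiculescu showed that quasidiagonality of C*-algebras is a homotopy invariant. We show that it is not a shape invariant. In fact, for $2\le n<\infty$, the reduced free group C*-algebra $C^*_r(\F_n)$ is shape equivalent to a nuclear quasidiagonal C*-algebra, namely to an inductive limit of one-dimensional noncommutative CW complexes.

It follows that $C^*_r(\F_n)$ is an inductive limit of semiprojective C*-algebras, which answers Blackadar's question for these algebras.

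We also construct an extension of a cone by a cone which has trivial shape and is not quasidiagonal. Thus an inductive limit of projective C*-algebras need not be quasidiagonal.
\end{abstract}

\tableofcontents

\section{Introduction}

Quasidiagonality is defined by finite-dimensional approximations, but it behaves in many ways like a topological property. Voiculescu proved that it is invariant under homotopy equivalence, and in particular that contractible C*-algebras are quasidiagonal \cite{Voiculescu}. For C*-algebras with complicated local structure, homotopy equivalence is usually replaced by the coarser notion of shape equivalence, developed by Effros--Kaminker \cite{EK} and Blackadar \cite{Blackadar}. By a theorem of Dadarlat, two separable C*-algebras are shape equivalent exactly when they are homotopy equivalent through asymptotic homomorphisms \cite{DadarlatShape}. This raises the question whether quasidiagonality is a shape invariant and, in the basic case, whether a C*-algebra of trivial shape must be quasidiagonal. Voiculescu's theorem has been developed much further in the presence of complete positivity, nuclearity or exactness (\cite{DadarlatQD}, \cite{DP}, \cite{Gabe}), and Shulman proved its analogue for the MF property \cite{ShulmanHomotopy}. As far as we know, both questions have remained open. We answer both in the negative.

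\medskip

The first part of the paper concerns the standard example of a stably finite C*-algebra which is not quasidiagonal, the reduced C*-algebra of a free group \cite{Rosenberg}. It is known to resemble a nuclear C*-algebra in stable theories: free groups are K-amenable by a theorem of Cuntz \cite{Cuntz}, and Thomsen proved that all extensions of $C^*_r(\F_n)$ are semi-invertible \cite{Thomsen}. We prove that it has the shape of a nuclear C*-algebra, with no stabilization or suspension.

\medskip

{\bf Theorem.} {\it (Theorem \ref{main}, Corollary \ref{notInvariant}) For $2\le n<\infty$, the C*-algebra $C^*_r(\F_n)$ is shape equivalent to a unital inductive limit of one-dimensional noncommutative CW complexes. In particular, quasidiagonality is not a shape invariant, even among unital exact C*-algebras.}

\medskip

Blackadar asked whether every separable C*-algebra is an inductive limit of semiprojective C*-algebras (\cite{Blackadar}, see also \cite[Problem LXXXVIII]{STW}). Thiel proved that the class of such limits is closed under shape domination, and obtained many examples in this way \cite{ThielSP}. We do not settle Blackadar's question in general, but the theorem above settles it for the reduced free group algebras.

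\medskip

{\bf Corollary.} {\it (Corollary \ref{limitSP}) For $2\le n<\infty$, $C^*_r(\F_n)$ is an inductive limit of semiprojective C*-algebras.}

\medskip

The proof has two steps. First we find unitaries in a subhomogeneous subalgebra of $C^*_r(\F_n)$ which almost satisfy the norm relations of the free generators and have the same $K_1$-classes. This step builds on the theorem of Haagerup and Thorbj{\o}rnsen \cite{HT} and on Ozawa's way of transferring it to dimension drop algebras \cite{OzawaSelfless}. Then we connect these unitaries to the generators, almost preserving the relations along the way. This is done by multiplying them by freely independent unitaries, and it uses the selflessness of $C^*_r(\F_n)$ \cite{AGKP}.

The second part of the paper concerns trivial shape. Loring and Shulman proved that cones are inductive limits of projective C*-algebras \cite{LS}, and Thiel proved that the inductive limits of projective C*-algebras are precisely the C*-algebras of trivial shape \cite{ThielP}. Cones and projective C*-algebras are contractible, hence quasidiagonal. This does not extend to the whole class.

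\medskip

{\bf Theorem.} {\it (Theorem \ref{trivialShape}) There is a separable C*-algebra $E$ which has trivial shape and is not quasidiagonal. It is an extension
$$0\to C(K\otimes \mathcal O_2)\to E\to CQ\to 0$$
of a cone by a cone, and it is an inductive limit of projective C*-algebras.}

\medskip

\noindent The obstruction to quasidiagonality is a projection in a spatial tensor product. We build it from a Kazhdan projection, as in Wassermann's work \cite{Wassermann}, and from a shift on its range that was found by Ozawa in his proof that the hyperfinite II$_1$ factor is not quasidiagonal \cite{OzawaR}.

\section{Preliminaries}

All tensor products of C*-algebras are spatial, and all inductive systems are sequential. We write $CD=C_0((0,1],D)$ for the cone over $D$, $D_\omega$ for a norm ultrapower of $D$, and $U(D)$ for the unitary group of a unital C*-algebra $D$.

\bigskip

{\bf Shape.}

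\medskip

A $\ast$-homomorphism $\gamma: D\to A$ between separable C*-algebras is {\it semiprojective} if the following holds. For any increasing sequence of ideals $J_N$ in a C*-algebra $M$ and any $\ast$-homomorphism $\sigma: A\to M/\overline{\bigcup J_N}$, the map $\sigma\circ\gamma$ lifts to a $\ast$-homomorphism $D\to M/J_N$, for some $N$. The algebra $A$ is {\it semiprojective} if $\id_A$ is.

A {\it shape system} for $A$ is an inductive system with limit $A$ and with semiprojective connecting maps. Two separable C*-algebras are {\it shape equivalent} if they have shape systems $(A_i,\gamma_i)$ and $(C_i,\delta_i)$ for which there are $\ast$-homomorphisms $\alpha_i: A_i\to C_i$ and $\beta_i: C_i\to A_{i+1}$ with
\begin{equation}\label{intertwining}
\beta_i\circ\alpha_i\simeq\gamma_i,\qquad \alpha_{i+1}\circ\beta_i\simeq \delta_i .
\end{equation}
Here $\simeq$ denotes homotopy \cite{Blackadar}. An algebra has {\it trivial shape} if it is shape equivalent to $0$. We will use two theorems of Thiel about a separable C*-algebra $A$.

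\begin{itemize}
\item[(T1)] If $A$ is shape equivalent to an inductive limit of semiprojective C*-algebras, then $A$ is itself such a limit \cite{ThielSP}.
\item[(T2)] The following are equivalent: $A$ has trivial shape; every semiprojective $\ast$-homomorphism into $A$ is homotopic to zero; $A$ is an inductive limit of projective C*-algebras \cite{ThielP}.
\end{itemize}

A unital {\it one-dimensional noncommutative CW complex} (NCCW complex) is an algebra of the form
$$\{(a,f)\in F_0\oplus C([0,1],F_1)\;|\; f(0)=\rho_0(a),\ f(1)=\rho_1(a)\},$$
where $F_0,F_1$ are finite-dimensional and $\rho_0,\rho_1: F_0\to F_1$ are unital $\ast$-homomorphisms. Eilers, Loring and Pedersen proved that these algebras are semiprojective \cite{ELP}. An example is the dimension drop algebra
$$Z_{d_0,d_1}=\{f\in C([0,1],M_{d_0}\otimes M_{d_1})\;|\; f(0)\in M_{d_0}\otimes 1,\ f(1)\in 1\otimes M_{d_1}\}.$$

\bigskip

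{\bf Quasidiagonality.}

\medskip

A separable C*-algebra $A$ is {\it quasidiagonal} if there are completely positive contractive (cpc) maps $\phi_m: A\to M_{k_m}$ such that
$$\|\phi_m(ab)-\phi_m(a)\phi_m(b)\|\to 0\quad\text{and}\quad \|\phi_m(a)\|\to\|a\|,$$
for all $a,b\in A$. Subhomogeneous C*-algebras are quasidiagonal. By Arveson's extension theorem, so is the closure of an increasing union of quasidiagonal subalgebras.

\bigskip

{\bf Reduced free group C*-algebras.}

\medskip

Fix $2\le n<\infty$. Throughout, $B=C^*_r(\F_n)$, $u=(u_1,\dots,u_n)$ is the tuple of its canonical generators, and $\tau$ is its canonical trace. We write $B*B=C^*_r(\F_n*\F_n)$ for the reduced free product and identify $B$ with the first factor. A sequence of tuples {\it converges strongly} to a tuple $y$ if the norms and the traces of all $\ast$-polynomials in them converge to those for $y$. We need the following known results.

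\begin{itemize}
\item[(F1)] $B$ is simple and $\tau$ is its only tracial state \cite{Powers}.

\item[(F2)] Two unitaries in $B$ with the same $K_1$-class are connected in $U(B)$. If $R\subset B$ is a nonzero hereditary subalgebra, then every element of $K_1(B)$ is the class of a unitary in $1+R$.

Indeed, $B$ has stable rank one \cite{DHR}. Since $R$ is full, it also has stable rank one and $K_1(R)\to K_1(B)$ is an isomorphism. Finally, $U/U_0\cong K_1$ for unital algebras of stable rank one \cite{Rieffel}.

\item[(F3)] For coprime $d_0,d_1\ge 2$ there is a unital embedding $Z_{d_0,d_1}\to B$.

Indeed, $Z_{d_0,d_1}$ embeds unitally into the Jiang--Su algebra \cite{Rordam}, which embeds unitally into $C^*_r(\F_\infty)\subset B$ \cite{RobertNCCW}.

\item[(F4)] Let $s=(s_1,\dots,s_n)$ be a standard free semicircular family. There are $n$-tuples $X^{(d)}$ of self-adjoint matrices in $M_d$, $d\in\mathbb N$, such that $\|P(X^{(d)})\|\to\|P(s)\|$ for every noncommutative polynomial $P$ \cite{HT}.

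\item[(F5)] Suppose that tuples $y^{(m)}$ in $B$ converge strongly to a tuple $y$ in $B$, and let $w$ be a finite tuple in the second factor of $B*B$. Then $(y^{(m)},w)$ converges strongly to $(y,w)$. This is a special case of Skoufranis's theorem that strong convergence passes to reduced free products \cite{Skoufranis}.

\item[(F6)] There are an ultrafilter $\omega$ and a unital $\ast$-homomorphism $B*B\to B_\omega$ which restricts to the diagonal embedding on the first factor. This holds because $B$ is selfless in the sense of Robert \cite{RobertSelfless}, as proved by Amrutam, Gao, Kunnawalkam Elayavalli and Patchell \cite{AGKP}; see also \cite{LM}.
\end{itemize}

\section{Tempered tuples}

Let $a_1,a_2,\dots$ be an enumeration of the elements of $\mathbb C[\F_n]$ with coefficients in $\mathbb Q+i\mathbb Q$. A tuple $x\in U(D)^n$ defines a representation of $\F_n$, and we write $a(x)$ for the image of $a\in\mathbb C[\F_n]$. Products of tuples are taken coordinatewise, and the distance between tuples is the largest distance between corresponding coordinates.

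We call $x$ {\it $k$-tempered} if
$$\|a_i(x)\|<\|a_i(u)\|+1/k,\qquad i=1,\dots,k.$$
Two tuples are {\it $k$-connected} in $D$ if they are joined by a continuous path of $k$-tempered tuples in $U(D)^n$. Both properties are preserved by unital $\ast$-homomorphisms.

Let $B_k$ be the universal C*-algebra generated by a tuple $x$ of $n$ unitaries subject to the relations
$$\|a_i(x)\|\le\|a_i(u)\|+1/k,\qquad i=1,\dots,k.$$
The natural surjections $B_k\to B_{k+1}$ form an inductive system with limit $B$. They are semiprojective, because $C^*(\F_n)$ is semiprojective and the relations of $B_k$ hold in $B_{k+1}$ with strict inequalities. This is Blackadar's standard shape system for $B$ \cite{Blackadar}.

\medskip

We begin with two standard observations.

\begin{lemma}\label{chains}
(i) If $x,y\in U(B)^n$ are $(k+1)$-connected in $B_\omega$, then they are $k$-connected in $B$.

(ii) If the images of $x,y\in U(B_l)^n$ are $(k+1)$-connected in $B$, then their images are $k$-connected in $B_{l'}$ for all sufficiently large $l'$.
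\end{lemma}
\begin{proof}
There is $0<\eta<1$ such that, in any unital C*-algebra, a unitary tuple within $\eta$ of a $(k+1)$-tempered tuple is $k$-tempered. If $v,v'$ are unitaries with $\|v-v'\|<\eta$, then the path $v\exp(t\log(v^*v'))$, $t\in[0,1]$, stays within $\eta$ of $v$. So two tuples are $k$-connected as soon as they are the ends of a finite chain of $(k+1)$-tempered tuples with consecutive distances less than $\eta$.

In both (i) and (ii), subdividing the given path produces such a chain. The conditions on the chain are finitely many strict norm inequalities. Lift its interior terms to bounded families of unitary tuples in $B$ in case (i), and to unitary tuples in some $B_{l'}$ in case (ii). Use $x$ and $y$ as the lifts of its ends. The inequalities then hold at $\omega$-almost all coordinates, respectively for all large $l'$.
\end{proof}

\begin{lemma}\label{Haar}
Let $D$ be a unital C*-algebra with a faithful tracial state $\tau$, and let $D_0\subset D$ be a unital subalgebra. Let $x_1,\dots,x_n\in D$ be Haar unitaries such that $D_0,C^*(x_1),\dots,C^*(x_n)$ are free. Then for any $v\in U(D_0)^n$ and $a\in\mathbb C[\F_n]$
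$$\|a(xv)\|=\|a(vx)\|=\|a(u)\|.$$
\end{lemma}
\begin{proof}
A unitary $z$ is a Haar unitary free from a unital subalgebra $D_1$ if and only if
$$\tau(b_0z^{\epsilon_1}b_1\cdots z^{\epsilon_r}b_r)=0$$
whenever $r\ge1$, $\epsilon_i=\pm1$, $b_i\in D_1$, and $\tau(b_i)=0$ for those $0<i<r$ with $\epsilon_i\ne\epsilon_{i+1}$. This condition is preserved when $z$ is multiplied on either side by a unitary of $D_1$, since the elements $b_i$ at the changes of sign are only conjugated.

Apply this to one coordinate at a time, with $D_1$ generated by $D_0$ and the other coordinates. It follows that $xv$ and $vx$ are tuples of free Haar unitaries. Since the trace is faithful, each of them generates a canonical copy of $B$.
\end{proof}

The next lemma is essentially Ozawa's argument for embedding a free semicircular system into an ultrapower of the Jiang--Su algebra \cite{OzawaSelfless}. Let
$$L=\{(r,t)\in[0,1]^2\;|\;\max\{r,t\}=1\}.$$

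\begin{lemma}\label{matrices}
For every $k$ there are coprime $d_0,d_1\ge2$ and self-adjoint matrices $G_j\in M_{d_0}$, $H_j\in M_{d_1}$, $j=1,\dots,n$, such that the tuple
\begin{equation}\label{tuple}
\big(\zeta_j\, e^{irG_j}\otimes e^{itH_j}\big)_{j=1}^n
\end{equation}
is $k$-tempered for all $\zeta\in\T^n$ and $(r,t)\in L$.
\end{lemma}
\begin{proof}
Let $\mathcal S=C^*(s_1,\dots,s_n)$. It is exact, being a subalgebra of the Toeplitz--Cuntz algebra. Choose a continuous function $f:\mathbb R\to[-\pi,\pi]$ such that $h_j=f(s_j)$ is uniformly distributed on $[-\pi,\pi]$. Then the $e^{ih_j}$ are free Haar unitaries and generate a canonical copy of $B$.

By (F4), $s_j\mapsto (X_j^{(d)})_d$ defines an embedding $\mathcal S\to\prod M_d/\bigoplus M_d$. Under it $h_j$ is represented by $h_j^{(d)}=f(X_j^{(d)})$. If $D$ is exact, then
$$\Big(\big(\textstyle\prod M_d\big)\otimes D\Big)\Big/\Big(\big(\bigoplus M_d\big)\otimes D\Big)=\Big(\prod M_d\big/\bigoplus M_d\Big)\otimes D.$$
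Hence, for finitely many $c_i\in D$ and $b_i\in\mathcal S$ with representatives $(b_i^{(d)})_d$,
\begin{equation}\label{exactness}
\limsup_{d\to\infty}\Big\|\sum_i b_i^{(d)}\otimes c_i\Big\|=\Big\|\sum_i b_i\otimes c_i\Big\|.
\end{equation}
Fix $a\in\mathbb C[\F_n]$, $\zeta\in\T^n$ and $(r,t)\in L$. Using (\ref{exactness}) first with $D=M_{d_0}$ and then with $D=\mathcal S$, we obtain
\begin{equation}\label{iterated}
\limsup_{d_0\to\infty}\,\limsup_{d_1\to\infty}\big\|a\big(\zeta e^{irh^{(d_0)}}\otimes e^{ith^{(d_1)}}\big)\big\|
=\big\|a\big(\zeta e^{irh}\otimes e^{ith}\big)\big\|=\|a(u)\|.
\end{equation}
The last equality is Fell's absorption principle, which applies because $r=1$ or $t=1$.

The norms on the left of (\ref{iterated}) are Lipschitz functions of $(\zeta,r,t)$, with a constant independent of $d_0$ and $d_1$. By compactness, (\ref{iterated}) remains true with the supremum over $\T^n\times L$ inserted before the norm. Apply this to $a_1,\dots,a_k$. Choose $d_0$ large, and then choose $d_1$ large with $d_1\equiv1 \pmod{d_0}$. Put $G_j=h_j^{(d_0)}$ and $H_j=h_j^{(d_1)}$.
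\end{proof}

Lemma \ref{matrices} gives $k$-tempered tuples in $Z_{d_0,d_1}$, but their $K_1$-classes vanish. We correct this by attaching circles to both ends of the interval.

\begin{proposition}\label{existence}
For every $k$ there are a unital one-dimensional NCCW complex $C$, a $k$-tempered tuple $x\in U(C)^n$ and a unital $\ast$-homomorphism $\psi: C\to B$ such that $[\psi(x_j)]=[u_j]$ in $K_1(B)$, for all $j$.
\end{proposition}
\begin{proof}
Let $d_0,d_1,G_j,H_j$ be as in Lemma \ref{matrices}. Let $Y$ be the graph obtained from $[0,1]$ by attaching a wedge $Y_0$ of $n$ circles at $0$ and a wedge $Y_1$ of $n$ circles at $1$. Each circle is identified with $\T$ and is attached at $1\in\T$. Let
$$C=\{f\in C(Y,M_{d_0}\otimes M_{d_1})\;|\; f(Y_0)\subset M_{d_0}\otimes1,\ f(Y_1)\subset 1\otimes M_{d_1}\}.$$
This is a one-dimensional NCCW complex, with $F_0=M_{d_0}\oplus M_{d_1}$ and $F_1=M_{d_0d_1}\oplus M_{d_0}^{\oplus n}\oplus M_{d_1}^{\oplus n}$. We regard $Z_{d_0,d_1}$ as the subalgebra of functions that are constant on $Y_0$ and on $Y_1$. As a vector space,
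\begin{equation}\label{decomposition}
C=Z_{d_0,d_1}\oplus J_0\oplus J_1,
\end{equation}
where the $J_\nu=M_{d_\nu}\otimes C_0(Y_\nu\setminus\{\nu\})$, $\nu=0,1$, are orthogonal ideals.

Define $z_j\in Z_{d_0,d_1}$ by
$$z_j(t)=\exp\big(i\min\{1,2-2t\}\,G_j\otimes1+i\min\{1,2t\}\,1\otimes H_j\big),\qquad t\in[0,1].$$
It is the exponential of a skew-adjoint element of $Z_{d_0,d_1}$. Let $\zeta_{\nu,j}\in C$ be the scalar function which is the coordinate function on the $j$-th circle of $Y_\nu$ and is $1$ elsewhere. Put
$$x_j=z_j\,\zeta_{0,j}\,\zeta_{1,j}.$$
At each point of the compact space $Y$ the tuple $x$ has the form (\ref{tuple}). Hence $x$ is $k$-tempered.

Now we construct $\psi$. Let $Z'$ be the copy of $Z_{d_0,d_1}$ over the interval $[-1,2]$, and let $\varphi: Z'\to B$ be a unital embedding given by (F3). For $f\in Z_{d_0,d_1}$ let $\tilde f\in Z'$ be the extension of $f$ which is constant on $[-1,0]$ and on $[1,2]$. Let $D_0$ and $D_1$ be the hereditary subalgebras of $B$ generated by
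$$\varphi\big(C_0([-1,0),M_{d_0}\otimes1)\big)\quad\text{and}\quad \varphi\big(C_0((1,2],1\otimes M_{d_1})\big).$$
They are orthogonal. The corresponding restrictions of $\varphi$ are nondegenerate as maps into $D_0$ and $D_1$, so they extend to multiplier algebras. The constant functions then give unital $\ast$-homomorphisms $M_{d_\nu}\to M(D_\nu)$, and hence identifications
$$D_\nu=M_{d_\nu}\otimes R_\nu,\qquad R_\nu=e_{11}D_\nu e_{11}.$$
Regard $f(\nu)$ as an element of $M_{d_\nu}$. Since $\tilde f$ is constant on the two outer intervals,
\begin{equation}\label{multiplier}
\varphi(\tilde f)\,b=(f(\nu)\otimes1)\,b,\qquad b\,\varphi(\tilde f)=b\,(f(\nu)\otimes 1),
\end{equation}
for all $f\in Z_{d_0,d_1}$ and $b\in D_\nu$.

Since $\varphi$ is injective, functions with disjoint supports give $n$ pairwise orthogonal nonzero hereditary subalgebras $R_{\nu,1},\dots,R_{\nu,n}$ of $R_\nu$. Choose integers $m_0,m_1$ with $m_0d_0+m_1d_1=1$. By (F2) there are unitaries
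$$v_{\nu,j}\in1+R_{\nu,j}\quad\text{with}\quad [v_{\nu,j}]=m_\nu[u_j].$$
By orthogonality, functional calculus in $v_{\nu,1},\dots,v_{\nu,n}$ defines a $\ast$-homomorphism
$$C_0(Y_\nu\setminus\{\nu\})=\bigoplus_{j=1}^n C_0(\T\setminus\{1\})\to R_\nu.$$
Tensoring it with the identity of $M_{d_\nu}$, we get $\chi_\nu: J_\nu\to D_\nu$. Using (\ref{decomposition}), define
$$\psi(f+f_0+f_1)=\varphi(\tilde f)+\chi_0(f_0)+\chi_1(f_1).$$
By (\ref{multiplier}) and the orthogonality of $D_0$ and $D_1$, $\psi$ is a unital $\ast$-homomorphism.

We have $[\psi(z_j)]=0$. The unitary $\psi(\zeta_{\nu,j})=1+1_{d_\nu}\otimes(v_{\nu,j}-1)$ has class $d_\nu[v_{\nu,j}]$. Therefore
$$[\psi(x_j)]=(m_0d_0+m_1d_1)[u_j]=[u_j].\qedhere$$
\end{proof}

The next statement says that $K_1$ is the only obstruction to deforming a sufficiently tempered tuple in $B$ to the generators.

\begin{proposition}\label{uniqueness}
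For every $k$ there is $m$ with the following property. If $y\in U(B)^n$ is $m$-tempered and $[y_j]=[u_j]$ for all $j$, then $y$ and $u$ are $k$-connected in $B$.
\end{proposition}
\begin{proof}
Suppose that for each $m$ there is a counterexample $y^{(m)}$. For any free ultrafilter $\omega'$ on $\mathbb N$, the assignment $u_j\mapsto(y_j^{(m)})_m$ defines a unital $\ast$-homomorphism $B\to B_{\omega'}$. By (F1) it is isometric and trace preserving. Hence $y^{(m)}$ converges strongly to $u$.

Choose $n$ free generators of the commutator subgroup of the second copy of $\F_n$ in $\F_n*\F_n$. The corresponding unitaries $w_1,\dots,w_n$ are free Haar unitaries with trivial $K_1$-classes in the second factor of $B*B$. By (F2) there is a path $w(t)$, $t\in[0,1]$, of unitary tuples in that factor with $w(0)=(1,\dots,1)$ and $w(1)=w$.

By (F5) and Lemma \ref{Haar}, for each $a\in\mathbb C[\F_n]$ and each $t$,
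$$\lim_{m\to\infty}\|a(y^{(m)}w(t))\|=\|a(uw(t))\|=\|a(u)\|.$$
The functions $t\mapsto\|a(y^{(m)}w(t))\|$ are equicontinuous, so the convergence is uniform in $t$. Fix $m$ so large that, for $y=y^{(m)}$, all the tuples $yw(t)$ are $(k+1)$-tempered.

By (F2) there is a path $v(t)$ in $U(B)^n$ from $u$ to $y$. Consider the following three paths in $B*B$:
$$uw(t)\ \text{ from $u$ to $uw$},\qquad v(t)w\ \text{ from $uw$ to $yw$},\qquad yw(1-t)\ \text{ from $yw$ to $y$}.$$
The first consists of $(k+1)$-tempered tuples by Lemma \ref{Haar} applied to the Haar tuple $u$. The same is true for the second by Lemma \ref{Haar} applied to the Haar tuple $w$, and for the third by the choice of $m$. Thus $u$ and $y$ are $(k+1)$-connected in $B*B$, and hence in $B_\omega$ by (F6). By Lemma \ref{chains}(i) they are $k$-connected in $B$, a contradiction.
\end{proof}

\section{The shape of $C^*_r(\F_n)$ and applications}

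\subsection{A nuclear C*-algebra of the same shape}

\begin{theorem}\label{main}
For $2\le n<\infty$, the C*-algebra $C^*_r(\F_n)$ is shape equivalent to a unital inductive limit of one-dimensional NCCW complexes.
\end{theorem}
\begin{proof}
We construct integers $1=k_1<k_2<\cdots$, one-dimensional NCCW complexes $C_i$, and unital $\ast$-homomorphisms
$$B_{k_i}\xrightarrow{\ \alpha_i\ }C_i\xrightarrow{\ \beta_i\ }B_{k_{i+1}}$$
whose composition is homotopic to the natural surjection $\gamma_i: B_{k_i}\to B_{k_{i+1}}$.

Suppose $k_i$ is given. Let $m\ge k_i$ be as in Proposition \ref{uniqueness} for $k=k_i+1$. Proposition \ref{existence} gives a complex $C_i$, an $m$-tempered tuple $x\in U(C_i)^n$ and a unital $\ast$-homomorphism $\psi: C_i\to B$ with $[\psi(x_j)]=[u_j]$ for all $j$. The tuple $x$ defines $\alpha_i: B_{k_i}\to C_i$. By the choice of $m$, the tuples $\psi(x)$ and $u$ are $(k_i+1)$-connected in $B$.

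Since $C_i$ is semiprojective, $\psi$ lifts to a $\ast$-homomorphism $\beta: C_i\to B_l$, for some $l$. The projection $1-\beta(1)$ vanishes in the limit, so after increasing $l$ we can assume that $\beta$ is unital. By Lemma \ref{chains}(ii) there is $k_{i+1}>\max\{l,k_i\}$ such that the image of $\beta(x)$ in $B_{k_{i+1}}$ is $k_i$-connected to the tuple of generators. Let $\beta_i$ be the composition of $\beta$ with $B_l\to B_{k_{i+1}}$. A path of $k_i$-tempered tuples in $B_{k_{i+1}}$ defines a $\ast$-homomorphism $B_{k_i}\to C([0,1],B_{k_{i+1}})$. Therefore $\beta_i\circ\alpha_i\simeq\gamma_i$, and the construction is complete.

Put $\delta_i=\alpha_{i+1}\circ\beta_i$ and $A=\varinjlim(C_i,\delta_i)$. Since each $C_i$ is semiprojective, $(C_i,\delta_i)$ is a shape system for $A$. Also $(B_{k_i},\gamma_i)$ is a shape system for $B$, and (\ref{intertwining}) holds. Thus $A$ and $B$ are shape equivalent.
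\end{proof}

\subsection{An application: Inductive limits of semiprojective C*-algebras}

\begin{corollary}\label{limitSP}
For $2\le n<\infty$, $C^*_r(\F_n)$ is an inductive limit of semiprojective C*-algebras.
\end{corollary}
\begin{proof}
One-dimensional NCCW complexes are semiprojective, so this follows from Theorem \ref{main} and (T1).
\end{proof}

\subsection{An application: Quasidiagonality is not a shape invariant}

\begin{corollary}\label{notInvariant}
There are two shape equivalent separable unital exact C*-algebras of which exactly one is quasidiagonal. The quasidiagonal one can be chosen nuclear.
\end{corollary}
\begin{proof}
The algebra $A$ in the proof of Theorem \ref{main} is the closure of the increasing union of the images of the $C_i$. These images are subhomogeneous, so $A$ is nuclear and quasidiagonal. The algebra $C^*_r(\F_n)$ is exact. It is not quasidiagonal by Rosenberg's theorem \cite{Rosenberg}, since $\F_n$ is not amenable.
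\end{proof}

\begin{remark}\label{exactRemark}
An exact C*-algebra $A$ of trivial shape is quasidiagonal. Indeed, by (T2), $A\otimes\mathcal O_2\otimes K$ is an inductive limit of contractible algebras, so it has no nonzero projections. Gabe proved that separable, exact, traceless, stably projectionless C*-algebras embed into AF algebras \cite{Gabe}, and this applies to $A\otimes\mathcal O_2$. So the example in the next section is necessarily non-exact.
\end{remark}

\section{Trivial shape without quasidiagonality}

\subsection{Mapping cones}

The {\it mapping cone} of a surjective $\ast$-homomorphism $q: N\to Q$ with kernel $I$ is
$$E_q=\{(b,g)\in N\oplus CQ\;|\; g(1)=q(b)\}.$$
Identifying $b\in I$ with $(b,0)$, we have an exact sequence
\begin{equation}\label{coneExtension}
0\to I\to E_q\to CQ\to0.
\end{equation}
In the next proof we evaluate the variable of a cone at a quasicentral approximate unit. This device comes from Connes and Higson \cite{CH}. For general lifting theorems for cones and for homotopies based on quasicentral approximate units, see \cite{LS}, \cite{ShulmanCones}, \cite{ShulmanHomotopy}.

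\begin{proposition}\label{mappingCone}
If $N$ is separable and $I$ is contractible, then $E_q$ has trivial shape.
\end{proposition}
\begin{proof}
The map $\sigma: CN\to E_q$, $\sigma(f)=(f(1),q\circ f)$, is a surjective $\ast$-homomorphism with kernel $C_0((0,1),I)$. Let
$$\mathcal P=\{f\in C([0,1],E_q)\;|\; f(0)\in I\},$$
and let $M$ be the C*-algebra of bounded sequences $(f_m)$ in $\mathcal P$ for which $f_m(1)$ does not depend on $m$. Let $\epsilon: M\to E_q$ send a sequence to this common value. Let $J_l\subset M$ be the ideal of sequences with $f_m=0$ for all $m>l$. Then $J=\overline{\bigcup J_l}$ consists of the sequences in $M$ that tend to zero, and $\epsilon$ vanishes on $J$.

\medskip

{\it Claim:} There is a $\ast$-homomorphism $\Phi: E_q\to M/J$ with $\epsilon\circ\Phi=\id$.

{\it Proof of Claim:} Adjoin new units to $N$ and $Q$, and extend $q$ to $q^+: N^+\to Q^+$. Then $E_q$ is an ideal in
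$$\tilde E=\{(b,g)\in N^+\oplus C([0,1],Q^+)\;|\; g(1)=q^+(b)\}.$$
We embed $N$ into $\tilde E$ by pairing $b$ with the constant function $q(b)$. Let $(e_m)$ be an approximate unit of $I$ which is quasicentral in $N$. Define positive contractions $h_m\in C([0,1],\tilde E)$ by
$$h_m(r)=\big(r1+(1-r)e_m,\ t\mapsto rt\cdot1\big).$$
Then $\|[h_m,b]\|\to0$ for every $b\in N$. For $f\in C_0(0,1]$ and $b\in N$,
$$\big(f(h_m)b\big)(r)=\big(f(r1+(1-r)e_m)\,b,\ t\mapsto f(rt)q(b)\big).$$
This element lies in $E_q$. It lies in $I$ when $r=0$, and it equals $\sigma(f\otimes b)$ when $r=1$. So $(f(h_m)b)_m\in M$. Since the commutators tend to zero, the formula
$$f\otimes b\mapsto (f(h_m)b)_m+J$$
defines a $\ast$-homomorphism $CN\to M/J$, and its composition with $\epsilon$ is $\sigma$.

If $b\in I$ and $f(t)=(1-t)f_0(t)$ with $f_0\in C_0(0,1]$, then
$$\|f(h_m)b\|\le\|f_0\|\,\|(1-e_m)b\|\to0.$$
Such tensors $f\otimes b$ span a dense subspace of $\ker\sigma$. Hence our $\ast$-homomorphism factors through $E_q$, which proves the claim.

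\medskip

Now let $\gamma: D\to E_q$ be semiprojective. Then $\Phi\circ\gamma$ lifts to a $\ast$-homomorphism $D\to M/J_l$, for some $l$. The coordinate $l+1$ of this lift is a $\ast$-homomorphism $D\to\mathcal P$ whose evaluation at $1$ is $\gamma$. So $\gamma$ is homotopic to a $\ast$-homomorphism into $I$, and hence to zero. By (T2), $E_q$ has trivial shape.
\end{proof}

\subsection{A projection that escapes to infinity}

The operators $P$ and $W$ in the following proof are taken from \cite{OzawaR}.

\begin{lemma}\label{projection}
There are a separable Hilbert space $H$, a separable C*-algebra $N$ with
$$I:=C_0([0,\infty),K(H))\subset N\subset C_b([0,\infty),K(H)),$$
and a nonzero projection $p\in N\otimes B(\bar H)$ such that

(i) $(q\otimes\id)(p)=0$, where $q: N\to N/I$ is the quotient map;

(ii) $(\mu\otimes\id)(p)$ is compact for every $\mu\in N^*$.
\end{lemma}
\begin{proof}
The group $\Gamma=SL_3(\mathbb Z)$ has property (T). For a prime $\ell$ it acts doubly transitively on the projective plane over the field with $\ell$ elements, so the functions with sum zero form an irreducible representation of dimension $\ell^2+\ell$. List these representations as $(\pi_k,H_k)$, $k\ge0$, in order of increasing dimension $d_k$. By Bertrand's postulate $\sup_k d_{k+1}/d_k<\infty$.

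Let $H=\bigoplus H_k$ and $\pi=\bigoplus\pi_k$, and let $z_k$ be the projection onto $H_k$. Put
$$\xi_k=d_k^{-1/2}\sum_i \eta_i\otimes\bar\eta_i\in H_k\otimes\bar H_k,$$
where $(\eta_i)$ is any orthonormal basis of $H_k$. By Schur's lemma, the $\xi_k$ form an orthonormal basis of the space of $\pi\otimes\bar\pi$-invariant vectors. By property (T), the projection $P$ onto this space belongs to the C*-algebra generated by $(\pi\otimes\bar\pi)(\Gamma)$, and hence to $B(H)\otimes B(\bar H)$.

Choose isometries $v_k: H_k\to H_{k+1}$ and let $a=\sum_k(d_{k+1}/d_k)^{1/4}v_k\in B(H)$. Then $(a\otimes\bar a)\xi_k\in H_{k+1}\otimes\bar H_{k+1}$ and
$$\langle(a\otimes\bar a)\xi_k,\xi_{k+1}\rangle=\Big(\frac{d_{k+1}}{d_k}\Big)^{1/2}\frac{d_k}{(d_kd_{k+1})^{1/2}}=1.$$
So $W=P(a\otimes\bar a)P\in B(H)\otimes B(\bar H)$ satisfies $W\xi_k=\xi_{k+1}$ and $W(1-P)=0$.

For $t\ge0$ put $c_k(t)=\cos(\pi(t-k)/2)$ if $|t-k|\le1$, and $c_k(t)=0$ otherwise. Then $\sum_kc_k(t)^2=1$. For each $t$ at most two of the $c_k(t)$ are nonzero, and their indices are consecutive. Let $c(t)=\sum_kc_k(t)z_k$, and define a cpc map
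$$\theta: B(H)\to C_b([0,\infty),K(H)),\qquad \theta(b)(t)=c(t)\,b\,c(t).$$
Put
$$p=(\theta\otimes\id)(P+W+W^*)\in C_b([0,\infty),K(H))\otimes B(\bar H).$$
Then $p(t)$ is the rank one projection onto the span of $\sum_kc_k(t)\xi_k$. The evaluations at points $t$ are jointly faithful on spatial tensor products, so $p$ is a nonzero projection. Choose a separable $N\supset I$ with $p\in N\otimes B(\bar H)$.

(i) Let $\rho$ be a matrix coefficient on $B(\bar H)$ given by two vectors in $\bigoplus_{k\le l}\bar H_k$. Then $(\id\otimes\rho)(p)$ vanishes for $t\ge l+1$, so it belongs to $I$. Slice maps by such functionals separate the points of $(N/I)\otimes B(\bar H)$. This gives (i).

(ii) Let $\kappa$ be the quotient map from $B(\bar H)$ onto the Calkin algebra. Since $p(t)\in K(H)\otimes K(\bar H)$, every evaluation of $(\id\otimes\kappa)(p)$ is zero. Hence $(\id\otimes\kappa)(p)=0$, and $\kappa((\mu\otimes\id)(p))=0$ for all $\mu\in N^*$.
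\end{proof}

\begin{lemma}\label{obstruction}
Let $A$ be a separable C*-algebra and $\mathcal H$ a Hilbert space. Suppose that $p\in A\otimes B(\mathcal H)$ is a nonzero projection such that $(\mu\otimes\id)(p)$ is compact for every $\mu\in A^*$. Then $\mathcal O_2\otimes A$ is not quasidiagonal.
\end{lemma}
\begin{proof}
Suppose $\phi_m:\mathcal O_2\otimes A\to M_{k_m}$ are cpc, asymptotically multiplicative and asymptotically isometric. The maps $\phi_m\otimes\id$ on $\mathcal O_2\otimes A\otimes B(\mathcal H)$ are contractive. They are asymptotically multiplicative on elementary tensors, and therefore everywhere.

For $b\in\mathcal O_2$, the matrix entries of $(\phi_m\otimes\id)(b\otimes p)$ have the form $(\mu\otimes\id)(p)$, so they are compact. Thus $b\mapsto\big((\phi_m\otimes\id)(b\otimes p)\big)_m$ defines a $\ast$-homomorphism
$$\mathcal O_2\to\prod_m \big(M_{k_m}\otimes K(\mathcal H)\big)\Big/\bigoplus_m \big(M_{k_m}\otimes K(\mathcal H)\big).$$
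Projections in this quotient lift to sequences of finite rank projections, and equivalent projections have eventually equal ranks. The unit of $\mathcal O_2$ is the sum of two orthogonal projections equivalent to itself, so its image is zero. That is,
$$\|(\phi_m\otimes\id)(1\otimes p)\|\to0.$$
Hence for every $\rho\in B(\mathcal H)^*$
$$\|(\id\otimes\rho)(p)\|=\lim_{m\to\infty}\big\|\phi_m\big(1\otimes(\id\otimes\rho)(p)\big)\big\|=0.$$
Therefore $p=0$, a contradiction.
\end{proof}

\subsection{An application: Inductive limits of projective C*-algebras}

\begin{theorem}\label{trivialShape}
There is a separable C*-algebra $E$ which has trivial shape and is not quasidiagonal. It is an extension
$$0\to C(K\otimes\mathcal O_2)\to E\to CQ\to0,$$
for some separable C*-algebra $Q$, and it is an inductive limit of projective C*-algebras.
\end{theorem}
\begin{proof}
Let $I$, $N$, $q$ and $p$ be as in Lemma \ref{projection}, and let $E=\mathcal O_2\otimes E_q$. Since $\mathcal O_2$ is nuclear, $E$ is the mapping cone of
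$$\id\otimes q:\ \mathcal O_2\otimes N\to Q:=\mathcal O_2\otimes(N/I).$$
The kernel of this map is $\mathcal O_2\otimes I$. It is isomorphic to the cone $C(K\otimes\mathcal O_2)$, because $[0,\infty)$ is homeomorphic to $(0,1]$. So (\ref{coneExtension}) gives the stated extension. By Proposition \ref{mappingCone}, $E$ has trivial shape, and by (T2) it is an inductive limit of projective C*-algebras.

Consider the cpc map
$$s: N\to E_q,\qquad s(b)=\big(b,\ t\mapsto tq(b)\big),$$
and let $\tilde p=(s\otimes\id)(p)\in E_q\otimes B(\bar H)$. By Lemma \ref{projection}(i), the inclusion
$$E_q\otimes B(\bar H)\subset\big(N\otimes B(\bar H)\big)\oplus\big(C(N/I)\otimes B(\bar H)\big)$$
sends $\tilde p$ to $(p,0)$. Hence $\tilde p$ is a nonzero projection. For $\mu\in E_q^*$, the operator
$$(\mu\otimes\id)(\tilde p)=\big((\mu\circ s)\otimes\id\big)(p)$$
is compact by Lemma \ref{projection}(ii). By Lemma \ref{obstruction}, $E$ is not quasidiagonal.
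\end{proof}

\end{document}
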